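\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bD}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M_\Lambda^\circ}
\newcommand{\cW}{\mathscr W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

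\title{\bf On the curvature of irreducible symplectic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a polynomial bound for the curvature of a compact hyperk\"ahler manifold or orbifold. It involves only the dimension, the volume of balls, and the area of the smallest rational curve in the twistor family, and it applies to arbitrarily collapsed metrics. We deduce a two-sided curvature estimate on the whole moduli space of Ricci-flat metrics of any deformation type, in terms of the distance from the period to the walls. As an application, we obtain global curvature bounds when the K\"ahler class tends to the boundary of the K\"ahler cone.
\end{abstract}

\section{Introduction}
A Ricci-flat K\"ahler metric on an irreducible symplectic manifold or orbifold has a \emph{period}. This is the positive three-space spanned in the second cohomology by the K\"ahler class and the real and imaginary parts of the holomorphic 2-form. Within a component of the marked moduli space, the period determines the metric up to scale. The three-spaces which occur are those orthogonal to no wall class. For manifolds this is due to Amerik and Verbitsky \cite{AV}. For orbifolds it is due to Menet and Rie\ss\ \cite[Theorem 5.4]{MR}.

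This description is qualitative. It does not say how curved the metric with a given period is, nor how fast the metric degenerates when the period approaches a wall or goes to infinity. The aim of this paper is to estimate the curvature from the period, in every dimension and for every deformation type.

Fix a connected component $\cM$ of the moduli space of marked irreducible symplectic orbifolds of complex dimension $2n$ with Beauville--Bogomolov lattice $\Lambda$. Let $\Gr$ be the symmetric space of positive three-spaces in $\Lambda\otimes\mathbb R$. Each wall class $D$ defines a \emph{wall} $\{W\in\Gr\mid W\perp D\}$. Fix the period $W_0$ of one metric, and set
$$d(W):=\dist(W,W_0),\qquad \delta(W):=\min\big(1,\ \dist(W,\text{union of the walls})\big).$$

\begin{thm}\label{main}
Let $N=1200n+1$. There is a constant $C$, depending only on $\cM$ and $W_0$, with the following property. For every $(X,\varphi)\in\cM$ and every Ricci-flat K\"ahler metric of volume one on $X$, with period $W$, we have
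$$\frac{e^{-Nd(W)}}{C\,\delta(W)}\ \le\ 1+\sup_X|\Rm|\ \le\ \frac{C\,e^{Nd(W)}}{\delta(W)}.$$
\end{thm}

On a bounded subset of $\Gr$, the theorem determines $1+\sup|\Rm|$ up to a constant factor, also where several walls meet. At infinity, where the metrics can collapse, the additional factor is polynomial in the height $e^{d(W)}$ of the period.

The upper bound comes from an estimate which does not refer to a deformation type. Let $X$ be a compact connected hyperk\"ahler orbifold of real dimension $4n$, with complex structures $I_\zeta$, $\zeta\in S^2$. Let $a(X)\in(0,\infty]$ be the infimum of the areas of the rational curves in all the spaces $(X,I_\zeta)$. Let
$$v(r):=\inf_{x\in X}\frac{\vol B(x,r)}{\vol B_{\mathbb R^{4n}}(0,r)}.$$

\begin{thm}\label{universal}
There is a constant $C(n)$ such that, whenever $0<r^2\le a(X)$,
$$\sup_X|\Rm|\ \le\ C(n)\,r^{-2}\,v(r)^{-300}.$$
\end{thm}

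Thus large curvature has only two possible causes, a small rational curve or a loss of volume, and the dependence on both is polynomial. There is no hypothesis on the topology, on a polarization, or on an integral of the curvature. We make no claim that the exponent $300$ is optimal (see Remark \ref{exponent}).

For the boundary of the K\"ahler cone, we obtain the following.

\begin{cor}\label{boundary}
Let $X$ be an irreducible symplectic orbifold with $b_2(X)\ge5$. Let $\omega$ be a K\"ahler class and $\beta\neq0$ a class on the boundary of the K\"ahler cone. For $0<t\le1$, let $g_t$ be the Ricci-flat metric in the class $\beta+t\omega$.
\begin{itemize}
\item[(i)] If $q(\beta)>0$, then $C^{-1}t^{-1}\le 1+\sup_X|\Rm(g_t)|\le Ct^{-1}$.
\item[(ii)] If $q(\beta)=0$ and $\beta$ is rational, then $\sup_X|\Rm(g_t)|\le Ct^{-1-N/2}$.
\end{itemize}
Here $C$ is independent of $t$.
\end{cor}

Part (ii) applies to the metrics which collapse along a Lagrangian fibration, and it includes all the singular fibres.

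Much is known about these questions for K3 surfaces. Non-collapsed curvature concentration is modelled on Kronheimer's ALE spaces \cite{BKN,Kro}, and Tazoe \cite{Taz} computes the bubbles of polarized families from the periods. The curvature of collapsing metrics is described in several regimes by gluing \cite{GW,Fos,HSVZ}, and the general collapsing theory is developed in \cite{CT,SZ}. These works rely on explicit models, or on the fact that the $L^2$ norm of the curvature is scale invariant in real dimension four. In higher dimension, the general estimates of \cite{Tos,GTZ,HT} hold away from the contracted locus or from the singular fibres. Our proof uses no local model and no limit space.

We study instead the Nevanlinna characteristic $T$ and the area $A$ of holomorphic discs, for all the $I_\zeta$ simultaneously. An extremal disc has four natural variations, and at each point of its boundary they span a quaternionic line. Adding the four second variations gives a maximum principle with no curvature term (Proposition \ref{second}). We use it twice.
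\begin{itemize}
\item Curvature at a single point forces discs with $T\ge c\,A^2\sup|\Rm|$, for all areas below $a(X)$.
\item A heat flow estimate shows that these discs cannot travel far unless $X$ is very collapsed. For discs which do not travel far, the maximum principle forces $T$ to become infinite at a bounded area, which requires a rational curve.
\end{itemize}

Several ingredients have well-known ancestors. Our extremal discs resemble the stationary discs of Lempert \cite{Lem}. Holomorphic discs have also been used recently to construct rational curves analytically \cite{DGX,LSWZ}. Lemma \ref{harnack} is the quaternionic analogue of the matrix Harnack inequalities of Hamilton and Cao--Ni \cite{Ham1,CN}, and rests on a curvature identity of the kind used in \cite{KLZ}. Proposition \ref{loops} uses Ni's version \cite{Ni} of Perelman's entropy formula. Lemma \ref{forms} follows Hamilton's derivation of monotonicity formulas \cite{Ham2}.

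Section \ref{reminders} collects the results that we quote. Section \ref{heat} contains the heat flow estimates, and Section \ref{discs} the maximum principle for discs. Theorem \ref{universal} is proved in Section \ref{proofuniversal}. Theorem \ref{main} and Corollary \ref{boundary} are deduced in Section \ref{walls}.

\section{Reminder on hyperk\"ahler orbifolds}\label{reminders}
\subsection{Conventions}
Throughout, $(X,g)$ is a compact connected effective hyperk\"ahler orbifold of real dimension $4n$, and $\omega_\zeta=g(I_\zeta\cdot,\cdot)$. Any $I=I_\zeta$ can be completed to a triple $I,J,K$ with $IJ=K$. Up to the end of Section \ref{proofuniversal}, the letters $C$ and $c$ denote positive constants depending only on $n$, unless stated otherwise.

Discs and loops in $X$ are maps in the orbifold sense. They are given by compatible local lifts to uniformizing charts, so they pull back $TX$ to a vector bundle. A \emph{rational curve} is a non-constant holomorphic map from $\mathbb P^1$ to the complex space underlying some $(X,I_\zeta)$. A reader interested only in manifolds can ignore these distinctions.

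\subsection{The heat kernel}
Let $P_t=e^{t\Delta}$, with kernel $H_t(x,y)$. Since $g$ is Ricci-flat, the following standard facts hold (see \cite{LY,BGL}). Their proofs, by the Bochner formula, comparison geometry and the maximum principle, apply to compact orbifolds.
\begin{itemize}
\item[(H1)] The Bishop--Gromov inequality holds. In particular $v$ is non-increasing and $v\le1$. Moreover $\Delta\, d(x,\cdot)^2\le8n$ as distributions, so $\int d(x,y)^2H_t(x,y)\,dy\le8nt$.
\item[(H2)] We have $H_t(x,y)\ge(4\pi t)^{-2n}e^{-d(x,y)^2/4t}$. For $t\le r^2$ we have $H_t+\sqrt t\,|\nabla H_t|\le Cv(r)^{-1}t^{-2n}$.
\item[(H3)] The heat flow on 1-forms commutes with $d$ and with each $I_\zeta$, and $|P_t\theta|\le P_t|\theta|$. For a function $\phi$ we have $P_t(\phi^2)-(P_t\phi)^2\le2tP_t|\nabla\phi|^2$.
\item[(H4)] The first non-zero eigenvalue of $-\Delta$ is at least $c\,(\diam X)^{-2}$.
\end{itemize}

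\subsection{Periods and wall divisors}\label{reminderwalls}
Let $(X,\varphi)\in\cM$. We identify $H^2(X,\Z)$ with $\Lambda$, and write $q$ and $(\,,\,)_q$ for the Beauville--Bogomolov form. The Fujiki relation says that $\int\alpha^{2n}$ is a fixed positive multiple of $q(\alpha)^n$. Every K\"ahler class contains a unique Ricci-flat metric. This metric is hyperk\"ahler, and all the $(X,I_\zeta)$ belong to $\cM$ \cite[Theorems 3.17 and 5.4]{Men}.

By \cite[Sections 4.2 and 5.2]{MR}, there is a set $\cW\subset\Lambda$ of classes of negative square, the \emph{wall classes}, with the following properties.
\begin{itemize}
\item[(W1)] The primitive wall divisors of $X$ are the elements of $\cW$ of type $(1,1)$. None of them is orthogonal to a K\"ahler class $\omega$. A class $\alpha$ of the positive cone is K\"ahler if and only if $(\alpha,D)_q(\omega,D)_q>0$ for all wall divisors $D$.
\item[(W2)] Consider two elements of $\cM$ with the same line $H^{2,0}$ and with proportional K\"ahler classes of the same volume. Then they are isomorphic, by a map which identifies these classes.
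\item[(W3)] If $b_2\ge5$, then $q$ is bounded on $\cW$.
\end{itemize}

For $W\in\Gr$, write $x=x_W+x_{W^\perp}$ and $\|x\|_W^2=q(x_W)-q(x_{W^\perp})$. Two points $W,W'$ of $\Gr$ have orthonormal bases $(e_j)$ and $(\cosh t_j\,e_j+\sinh t_j\,u_j)$ with $t_j\ge0$. Here the vectors $u_j\in W^\perp$ with $t_j>0$ are orthogonal and of square $-1$. We normalize the distance by $\dist(W,W')^2=\sum t_j^2$. Then
\begin{equation}\label{grass}
\|x\|_{W'}\le e^{\dist(W,W')}\|x\|_W,\qquad
\tanh\dist\big(W,\text{wall of }D\big)=\frac{\|D_W\|_W}{\|D_{W^\perp}\|_W}.
\end{equation}

\section{Heat flow estimates}\label{heat}
In this section $r>0$ is fixed and $v=v(r)$.

\subsection{The quaternionic Hessian}
\begin{defi}
The \emph{quaternionic Hessian} of a function $\phi$ is the quadratic form
$$\cH\phi(\xi):=\nabla^2\phi(\xi,\xi)+\nabla^2\phi(I\xi,I\xi)+\nabla^2\phi(J\xi,J\xi)+\nabla^2\phi(K\xi,K\xi).$$
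We write $\cH\phi\ge k$ if $\cH\phi(\xi)\ge k|\xi|^2$ for all $\xi$, and similarly for upper bounds.
\end{defi}

\begin{lemma}\label{harnack}
A positive solution $u$ of the heat equation on $X\times(0,\infty)$ satisfies
$$\cH\log u\ge-\frac2t\qquad\text{and}\qquad -\frac2t\,u\ \le\ \cH u\ \le\ \Delta u+\frac{2(n-1)}t\,u.$$
\end{lemma}
\begin{proof}
On a K\"ahler manifold, $\Rm(\xi,w,w,\xi)+\Rm(I\xi,w,w,I\xi)=\Rm(\xi,I\xi,Iw,w)$. The right hand side changes sign when $\xi$ is replaced by $J\xi$, because $IJ=-JI$ and $\Rm(J\cdot,J\cdot)=\Rm$. Hence
\begin{equation}\label{cancel}
\sum_{\xi'\in\{\xi,I\xi,J\xi,K\xi\}}\Rm(\xi',w,w,\xi')=0.
\end{equation}
Let $\phi=\log u$, so that $\partial_t\phi=\Delta\phi+|\nabla\phi|^2$. Differentiating twice gives
$$(\partial_t-\Delta-2\nabla_{\nabla\phi})\phi_{ij}=2\phi_{ik}\phi_{jk}+2\Rm_{iklj}(\phi_{kl}+\phi_k\phi_l).$$
By (\ref{cancel}), the last term disappears from the equation for $\cH\phi$. On a unit vector $\xi$, the first term contributes at least $\frac12\cH\phi(\xi)^2$ by Cauchy--Schwarz. So the minimum $m(t)$ of $\cH\phi$ on the unit tangent bundle satisfies $m'\ge m^2/2$. This gives $m\ge-2/t$, and therefore $\cH u\ge-2u/t$.

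Finally, $\Delta u$ is the sum of the values of $\cH u$ on unit vectors in $n$ orthogonal quaternionic lines. The lower bound on $n-1$ of these lines gives the upper bound on the last one.
\end{proof}

\begin{lemma}\label{potentials}
Let $x_0\in X$ and $L>0$.
\begin{itemize}
\item[(i)] There is a smooth function $\chi_0>0$ such that
$$|\sqrt{\chi_0}-d(x_0,\cdot)|\le\sqrt{8n}\,L,\qquad|\nabla\chi_0|\le2\sqrt{\chi_0},\qquad\cH\chi_0\le8n+2nL^{-2}\chi_0.$$
\item[(ii)] If $L\le c\,v^{1/4}r$, there is a smooth function $\psi_0$ such that
$$-Cv^{-1}L^2\le\psi_0\le0,\qquad|\nabla\psi_0|\le Cv^{-1}L,\qquad\cH\psi_0\ge1\ \text{ on }B(x_0,L).$$
\end{itemize}
\end{lemma}
\begin{proof}
(i) Take $\chi_0=P_{L^2}\big(d(x_0,\cdot)^2\big)$. The first inequality follows from (H1) and the triangle inequality in $L^2$, and the second from (H3). The third follows from Lemma \ref{harnack} and $\Delta\chi_0\le8n$.

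(ii) Write $H_t=H_t(x_0,\cdot)$ and set $G=\int_{L^2}^{r^2}t^{2n-2}H_t\,dt$. By (H2), we have $0\le G\le Cv^{-1}L^{-2}$ and $|\nabla G|\le Cv^{-1}L^{-3}$. Lemma \ref{harnack} says that $\cH(t^{2n-2}H_t)\le\partial_t(t^{2n-2}H_t)$. So on $B(x_0,L)$,
$$\cH G\le r^{4n-4}H_{r^2}-L^{4n-4}H_{L^2}\le Cv^{-1}r^{-4}-c_0L^{-4},$$
where $c_0=(4\pi)^{-2n}e^{-1/4}$. The hypothesis makes this at most $-\frac12c_0L^{-4}$. Take $\psi_0=-2c_0^{-1}L^4G$.
\end{proof}

\subsection{Heat flow of a loop}
The next proposition says that a short closed curve, viewed as a current, decays under the heat flow unless $X$ is collapsed.

\begin{prop}\label{loops}
Let $\gamma$ be a loop of length $\ell$, let $\theta$ be a 1-form with $|\theta|\le1$, and let $0<\tau\le r^2$. Then
$$\Big|\int_\gamma P_\tau\theta\Big|\le C\,\ell\,\Big(\frac{\ell}{v\sqrt\tau}\Big)^{1/10}.$$
\end{prop}
\begin{proof}
We may assume $0<\ell^2\le\tau$. Let $u_t=e^{-h}$ be the heat flow of the normalized length measure of $\gamma$, and let $d\mu_t=u_t\,d\!\vol$. Define a vector field $Y_t$ by $\int\alpha(Y_t)\,d\!\vol=\ell^{-1}\int_\gamma P_t\alpha$ for all 1-forms $\alpha$. It solves the heat equation, and $\Div Y_t=0$ because $\gamma$ is closed. By (H3), the field $y=Y_t/u_t$ satisfies $|y|\le1$.

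We have $|\int_\gamma P_\tau\theta|\le\ell\,\|y\|_{L^2(\mu_\tau)}$, so it suffices to estimate this norm. From $(\partial_t-\Delta)(|Y_t|^2/u_t)=-2u_t|\nabla y|^2$ we get, as long as $y\not\equiv0$,
\begin{equation}\label{frequency}
t\frac d{dt}\log\int|y|^2d\mu_t=-\nu(t),\qquad\nu(t):=\frac{2t\int|\nabla y|^2d\mu_t}{\int|y|^2d\mu_t}.
\end{equation}

\emph{The entropy.} Set $\eps(t)^2=\int|2t\nabla^2h-g|^2d\mu_t$ and
$$\mathcal S(t)=\int\big(h+t|\nabla h|^2\big)d\mu_t-2n\log t.$$
The entropy formula \cite{Ni} reads $\mathcal S'=-\eps^2/2t$. Lemma \ref{harnack} gives $t\int|\nabla h|^2d\mu_t=t\int\Delta h\,d\mu_t\le2n$. Together with (H1) and the lower bound in (H2), this gives $\mathcal S(\ell^2)\le C$. The upper bound in (H2) gives $\mathcal S(\tau)\ge\log v-C$. Therefore
\begin{equation}\label{entropy}
\int_{\ell^2}^\tau\eps(t)^2\,\frac{dt}t\le2\log\frac1v+C.
\end{equation}

\emph{A lower bound for $\nu$.} Fix $t\ge\ell^2$, and rescale $y$ so that $\int|y|^2d\mu_t=1$. The $\mu_t$-variance of a function $\phi$ is the mean over $\gamma$ of $P_t(\phi^2)-(P_t\phi)^2$, plus the variance of $P_t\phi$ over $\gamma$. By (H3) and Wirtinger's inequality, it is at most $3t\int|\nabla\phi|^2d\mu_t$. So $m=\int|y|\,d\mu_t$ satisfies $1-m\le1-m^2\le\frac32\nu$.

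Let $z=2y/(1+|y|^2)$. Then $|z|\le1$, $|\nabla z|\le2|\nabla y|$, and $g(y,z)\ge|y|-\frac12(1-|y|)^2$. Hence
$$\int g(y,z)\,d\mu_t\ge2m-1\ge1-3\nu.$$
On the other hand $\Div y=dh(y)$. Since the Ricci tensor vanishes, integration by parts gives
$$\int\nabla_iy_j\nabla_jz_i\,d\mu_t=-\int\nabla^2h(y,z)\,d\mu_t.$$
It follows that
$$\int g(y,z)\,d\mu_t=-2t\int\nabla_iy_j\nabla_jz_i\,d\mu_t-\int(2t\nabla^2h-g)(y,z)\,d\mu_t\le2\nu+\eps.$$
Thus $5\nu\ge1-\eps\ge\frac12(1-\eps^2)$. We insert this in (\ref{frequency}), integrate from $\ell^2$ to $\tau$, and use (\ref{entropy}). The result is $\int|y|^2d\mu_\tau\le C(\ell^2/v^2\tau)^{1/10}$.
\end{proof}

\subsection{Application: displacement of a holomorphic disc}
On the unit disc $\bD$ we use the coordinates $z=e^{t+is}$ with $t<0$. A map $f$ is $I$-holomorphic if $f_t+If_s=0$, and its area is then $\iint|f_t|^2\,ds\,dt$.

\begin{cor}\label{displacement}
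Assume $|\Rm|\le1$ and $1\le R\le r^2$. Let $f:\overline\bD\to X$ be smooth, holomorphic for some $I=I_\zeta$, and of area at most $R$. Then
$$\frac1{2\pi}\int_0^{2\pi}d\big(f(0),f(e^{is})\big)\,ds\le Cv^{-2}R^{39/40}.$$
\end{cor}
\begin{proof}
Let $b=P_R\,d(f(0),\cdot)$ and $\theta=db\circ I$. By (H3), $\theta$ is the image under $P_R$ of a 1-form of norm at most $1$. We claim that every loop $\gamma$ of length $\ell$ satisfies
\begin{equation}\label{quadratic}
\Big|\int_\gamma\theta\Big|\le Cv^{-2}R^{-1/40}\ell^2.
\end{equation}
For $\ell\ge cv$, this follows directly from Proposition \ref{loops}.

For shorter loops we use the local covers $\exp_x:B(0,c)\to X$. They are Ricci-flat with bounded curvature, so they have bounded geometry. Interior parabolic estimates give $|\nabla\theta|+|\nabla^2\theta|\le C$. Apply Proposition \ref{loops} and Stokes' formula to the images of round circles of radius $\rho$ centred at $0$. This gives
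$$\rho^2|d\theta|(x)\le Cv^{-1}R^{-1/20}\rho+C\rho^3.$$
With $\rho=cR^{-1/40}$, we obtain $|d\theta|\le Cv^{-1}R^{-1/40}$.

Now let $\ell<cv$, and take the local cover at a point of $\gamma$. We argue as in \cite{CGT}. If the first $k$ iterates of $\gamma$ define distinct local deck transformations and $k\ell$ is small, then a ball of definite radius in $X$ is covered at least $k$ times. This forces $k\le C/v$. So some iterate $\gamma^k$ with $k\le C/v$ lifts to a loop, which bounds a disc of area at most $C(k\ell)^2$. Hence $|\int_\gamma\theta|\le Ck\ell^2\sup|d\theta|$, and (\ref{quadratic}) is proved.

Let $\gamma_t=f(e^{t+i\,\cdot})$, of length $\ell(t)$. We have $\frac d{dt}\int b\circ\gamma_t\,ds=-\int_{\gamma_t}\theta$ and $\int\ell(t)^2dt\le2\pi R$. By (\ref{quadratic}), the mean of $b\circ f$ on $\partial\bD$ differs from $b(f(0))$ by at most $Cv^{-2}R^{39/40}$. To conclude, note that $|b-d(f(0),\cdot)|\le\sqrt{8nR}$ by (H1).
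\end{proof}

\section{A maximum principle for twistor discs}\label{discs}
\subsection{Extremal discs}
\begin{defi}
A \emph{twistor disc} is a map $f:\bD\to X$ of finite area which is holomorphic for some $I_\zeta$. Its area and its \emph{characteristic} are
$$A(f)=\int_\bD f^*\omega_\zeta,\qquad T(f)=\int_\bD\log\frac1{|z|}\,f^*\omega_\zeta=\int_{-\infty}^0A_t\,dt,$$
where $A_t$ is the area of the restriction of $f$ to $\{|z|<e^t\}$. We set
$$\cT(A):=\sup\{T(f)\mid A(f)\le A\}.$$
\end{defi}

Fix a number $A^+<a(X)$, a $C^2$ function $\Phi$ on $[0,A^+]$ with $\Phi'>0$, and two smooth functions $\psi,\chi$ on $X$. On the twistor discs of area at most $A^+$, consider
\begin{equation}\label{functional}
\cF(f):=T(f)-\Phi(A(f))+\int_{\partial\bD}\psi(f)\,ds-2\pi\chi(f(0)).
\end{equation}
The boundary integral is the limit of the integrals over the circles $|z|=e^t$ as $t\to0$. By Cauchy--Schwarz, the error at time $t$ is at most $\sup|\nabla\psi|\sqrt{2\pi|t|A^+}$.

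\begin{lemma}\label{existence}
The functional $\cF$ attains its maximum. The function $\cT$ is finite and upper semicontinuous on $(0,a(X))$.
\end{lemma}
\begin{proof}
The derivatives of the twistor discs of area at most $A^+$ are uniformly bounded on compact subsets of $\bD$. Otherwise, rescaling gives a non-constant holomorphic map $\C\to(X,I_\zeta)$ of area at most $A^+$. This map extends to a rational curve, contradicting $A^+<a(X)$.

So every sequence of such discs has a subsequence which converges smoothly on compact subsets. Along it, $A$ is lower semicontinuous. The characteristic converges, because the weight $\log(1/|z|)$ vanishes on $\partial\bD$. The boundary integral converges by the uniform estimate above. Both assertions follow.
\end{proof}

\begin{lemma}\label{regularity}
If $f$ maximizes $\cF$ and $A(f)<A^+$, then $f$ is smooth on $\overline\bD$.
\end{lemma}
\begin{proof}
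In this proof the constants may depend on all the data.

\emph{The map $f$ is Lipschitz.} Let $m$ be the measure $f^*\omega_\zeta$, and let $G=\log(1/|z|)$. Let $|z_0|=1$, $0<\rho\le\frac12$ and $\Omega=\bD\smallsetminus\overline B(z_0,\rho)$. Let $G_\Omega$ be the Green function of $\Omega$ with pole at $0$, extended by zero. We compare $f$ with its composition with a Riemann map $(\bD,0)\to(\Omega,0)$. By Jensen's formula,
$$\int_{\partial\bD}\psi(f)\,ds=2\pi\psi(f(0))+\int_\bD G\,\Delta(\psi\circ f),$$
and $|\Delta(\psi\circ f)|\le Cm$ as measures. So the maximality of $f$ gives
$$(\min\Phi')\,m(\bD\smallsetminus\Omega)\le C\int(G-G_\Omega)\,dm.$$
On $\bD\smallsetminus\Omega$ we have $G\le2\rho$. On $\Omega$, the maximum principle gives
$$G-G_\Omega\le2\rho^2\frac{1-|z|^2}{|z-z_0|^2}\le\frac{4\rho^2}{|z-z_0|}.$$
Therefore
$$m(B(z_0,\rho))\le C\rho^2\int\frac{dm(z)}{\max(\rho,|z-z_0|)}.$$
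Three successive applications of this inequality show that $m(B(z_0,\rho))$ is $O(\rho)$, then $O(\rho^2|\log\rho|)$, and then $O(\rho^2)$, uniformly in $z_0$. The mean value inequality for holomorphic maps of small area \cite[Section 4.3]{MS} now bounds $|df|$ on $\bD$.

\emph{Bootstrap.} The bundle $f^*TX$ has a holomorphic frame of class $W^{1,p}$ on $\bD$, for any given $p<\infty$. If $f\in C^\beta(\overline\bD)$ with $\beta\notin\Z$, the frame can be taken of class $C^\beta$. Let $\mathsf G$ be its Gram matrix.

On a disc with no boundary condition, $\bar\partial$ has a right inverse. So the $I_\zeta$-holomorphic maps of class $W^{1,p}$, $p>2$, form a Banach manifold. Its tangent space at $f$ consists of the holomorphic sections $h$ of $f^*TX$ of this class. With $\lambda=\Phi'(A(f))>0$, the first variation of $\cF$ gives
\begin{equation}\label{EL}
\iint g(h,f_t)\,ds\,dt=\int_{\partial\bD}g(h,\lambda f_t-\nabla\psi)\,ds+2\pi g(h(0),\nabla\chi).
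\end{equation}
Let $\Pi$ be the projection on the non-negative Fourier modes. In the frame, (\ref{EL}) becomes the following identity on $\partial\bD$:
$$\lambda\,\Pi(\mathsf Gf_t)=\Pi(\mathsf G\nabla\psi)+\text{const}+S,\qquad
S(z_0):=\frac1{2\pi}\iint\frac{(\mathsf Gf_t)(z)}{1-z_0\bar z}\,ds\,dt.$$
Suppose $f\in C^\beta$ with $\beta\notin\Z$. We already know this for $\beta<1$. The right hand side is then $C^\beta$, since $S$ is a Cauchy transform and gains one derivative.

The function $(1-\Pi)(\mathsf Gf_t)$ is also $C^\beta$. Indeed, $f_t=zf'$ is bounded and holomorphic. So subtracting a trigonometric polynomial of degree $k$ from $\mathsf G$ does not change the modes of $\mathsf Gf_t$ of order less than $-k$. By Jackson's theorem, the dyadic block of $\mathsf Gf_t$ at frequency $-k$ is $O(k^{-\beta})$.

Hence $f_t\in C^\beta$, so $f\in C^{\beta+1}$. We conclude by induction.
\end{proof}

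\subsection{The second variation}
Let $f$ be a maximizer of $\cF$ with $0<A(f)<A^+$, holomorphic for $I$. Write $A=A(f)$, $T=T(f)$ and $\lambda=\Phi'(A)$. For sections $h,w$ of $f^*TX$, set
$$(h,w)_t=\int_0^{2\pi}g(h,w)(e^{t+is})\,ds,\qquad(h,w)_\partial=(h,w)_{t=0},\qquad(h,w)_c=2\pi g(h(0),w(0)).$$
The boundary values of a section, together with its value at the centre, define an element of the Hilbert space
$$\mathcal E=L^2(\partial\bD,f^*TX)\oplus(f^*TX)_0,\qquad\langle\,,\rangle=(\,,)_\partial+(\,,)_c.$$
We denote its norm by $\|\cdot\|$. Let $\cO\subset\mathcal E$ be the closure of the space of smooth holomorphic sections. It contains $f_t$, which vanishes at the centre. Finally, set
$$e:=(\nabla\psi,-\nabla\chi)\in\mathcal E.$$

\begin{prop}\label{second}
There is a smooth holomorphic section $\eta$ of $f^*TX$ such that
\begin{equation}\label{eta}
\|\eta-\lambda f_t\|\le\|e\|,\qquad\|\eta\|^2=\lambda A-\langle\eta,e\rangle,
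\end{equation}
and
\begin{equation}\label{key}
4\|\eta\|^2+\int_{\partial\bD}\cH\psi(\eta)\,ds\ \le\ 2T+2\lambda A+A^2\Phi''(A)+2\pi\,\cH\chi(\eta(0))+8\|e\|^2.
\end{equation}
\end{prop}
\begin{proof}
Let $\cD=\nabla_t+I\nabla_s$. Its kernel consists of the holomorphic sections. Integrating by parts in $s$, we get
\begin{align}
\tfrac d{dt}(Kh,w)_t&=(K\cD h,w)_t+(Kh,\cD w)_t,\label{green1}\\
\tfrac d{dt}(h,w)_t&=(\cD h,w)_t+(h,\cD w)_t-2(I\nabla_sh,w)_t.\label{green2}
\end{align}

\subsubsection*{Step 1: The section $\eta$}
Let $\widehat K$ be the isometry of $\mathcal E$ which acts by $K$ on the boundary and by $-K$ at the centre. Integrating (\ref{green1}) gives
\begin{equation}\label{green3}
\langle\widehat Kh,w\rangle=\int_{-\infty}^0\big[(K\cD h,w)_t+(Kh,\cD w)_t\big]dt.
\end{equation}
In particular $\widehat K\cO\perp\cO$. In fact $\widehat K\cO=\cO^\perp$. To see this, let $w\perp\widehat K\cO$. Since $\cO$ is stable under $I$, the holomorphic symplectic form $\sigma$ satisfies $\int_{\partial\bD}\sigma(h,w)\,ds=2\pi\sigma(h(0),w(0))$ for all $h\in\cO$. In a holomorphic frame, $\sigma$ is an invertible holomorphic matrix. Testing with monomials shows that $w\in\cO$.

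The equation $\cD u=Kf_t$ is a $\bar\partial$-equation with smooth right hand side on $\overline\bD$. Let $u$ be its solution orthogonal to $\cO$, and write
$$u=\widehat K\eta,\qquad\eta\in\cO.$$
By (\ref{green3}),
\begin{equation}\label{gradient}
\langle h,\eta\rangle=\int_{-\infty}^0(h,f_t)_t\,dt\qquad\text{for all }h\in\cO.
\end{equation}
In the notation of the previous proof, this says $\Pi(\mathsf G\eta)=S+\text{const}$. The same argument on Fourier modes, now in $L^2$, shows that $\eta$ is smooth. Hence $u$ is smooth too.

Taking $h=f_t$ and $h=If_t$ in (\ref{gradient}), and using $u\perp\cO$, we find
\begin{equation}\label{dA}
\langle\eta,f_t\rangle=A,\qquad\langle I\eta,f_t\rangle=\langle u,f_t\rangle=\langle Iu,f_t\rangle=0.
\end{equation}
By (\ref{EL}) and (\ref{gradient}), $\eta$ is the orthogonal projection of $\lambda f_t-e$ to $\cO$. This proves (\ref{eta}).

It also shows that $w:=\widehat K(\lambda f_t-e)$ differs from $u$ by an element of $\cO$. So $w$ extends to a smooth section with $\cD w=Kf_t$. Since $f_t$ vanishes at the centre, we have
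\begin{equation}\label{centre}
\langle u,w\rangle=\|\eta\|^2,\qquad(\eta,\eta)_c\le\|e\|^2,\qquad|(u,w)_c|\le\|e\|^2.
\end{equation}

\subsubsection*{Step 2: Four variations}
Let $f^y$ be a path of discs with $f^0=f$, where $f^y$ is holomorphic for $I_y$ and $I_0=I$. Let $\xi$ be its velocity and $\dot\xi$ its covariant acceleration at $y=0$. Differentiating $f^y_t+I_yf^y_s=0$ gives $\cD\xi=-\dot If_s$ and
\begin{equation}\label{acceleration}
\cD\dot\xi=-2\dot I\nabla_s\xi-\ddot If_s-\big[\Rm(\xi,f_t)\xi+I\Rm(\xi,If_t)\xi\big].
\end{equation}
Conversely, by the implicit function theorem, every smooth solution of $\cD\xi=-\dot If_s$ is the velocity of such a path. We use four paths:
$$\begin{array}{c|cccc}
\xi&\eta&I\eta&u&Iu\\\hline
I_y&I&I&\cos y\,I+\sin y\,J&\cos y\,I+\sin y\,K
\end{array}$$
The last two are admissible because $-Jf_s=Kf_t$ and $-Kf_s=IKf_t$.

The form $\partial_y\omega_y$ vanishes on $I_y$-holomorphic curves. So $\frac d{dy}A_t(f^y)=(\partial_yf^y,f^y_t)_t$ for all $y$. Differentiating once more, we obtain along each path
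\begin{multline}\label{Fsecond}
0\ \ge\ \cF''=\mathcal L(\dot\xi)+\tfrac12\big[(\xi,\xi)_\partial-(\xi,\xi)_c\big]-\lambda(\xi,\nabla_t\xi)_\partial-\Phi''(A)\langle\xi,f_t\rangle^2\\
+\int_{\partial\bD}\nabla^2\psi(\xi,\xi)\,ds-2\pi\nabla^2\chi(\xi(0),\xi(0)).
\end{multline}
Here, for any smooth section $h$,
$$\mathcal L(h):=\int_{-\infty}^0(h,f_t)_t\,dt-\langle h,\lambda f_t-e\rangle=-\int_{-\infty}^0(K\cD h,w)_t\,dt.$$
The last equality is (\ref{green3}).

\subsubsection*{Step 3: Summation}
We add the four inequalities (\ref{Fsecond}), term by term.

The bracket in (\ref{acceleration}) changes sign when $\xi$ is replaced by $I\xi$. So the sum $h$ of the four accelerations satisfies $\cD h=-4J\nabla_su-2f_t$, that is,
$$K\cD h=4I\nabla_su-2Kf_t.$$
By (\ref{green1}), we have $(Kf_t,u)_t=(Kf_t,w)_t=A_t$. Then (\ref{green2}) gives $(I\nabla_su,w)_t=A_t-\frac12\frac d{dt}(u,w)_t$. Using (\ref{centre}), we get
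$$\mathcal L(h)=2\big[(u,w)_\partial-(u,w)_c\big]-2T\ \ge\ 2\|\eta\|^2-4\|e\|^2-2T.$$

On the boundary and at the centre, the four velocities are $\eta,I\eta,K\eta,J\eta$ up to signs. So the second terms add up to
$$2\|\eta\|^2-4(\eta,\eta)_c\ \ge\ 2\|\eta\|^2-4\|e\|^2.$$
For the same reason, the Hessian terms add up to $\int_{\partial\bD}\cH\psi(\eta)\,ds-2\pi\cH\chi(\eta(0))$.

On the boundary $u=K\eta$, so there $\nabla_tu=Kf_t-IK\nabla_s\eta=K(f_t-\nabla_t\eta)$. Therefore
$$\sum_\xi(\xi,\nabla_t\xi)_\partial=2(\eta,\nabla_t\eta)_\partial+2(\eta,f_t-\nabla_t\eta)_\partial=2A.$$
Finally, $\sum_\xi\langle\xi,f_t\rangle^2=A^2$ by (\ref{dA}). Collecting these terms gives (\ref{key}).
\end{proof}

\subsection{Application: curvature forces a large characteristic}
\begin{prop}\label{growth}
Assume that $X$ is not flat. Then the function
$$\kappa(A):=\frac{\cT(A)-A/2}{A^2}$$
is non-decreasing on $(0,a(X))$, and $\kappa\ge c\sup|\Rm|$. In particular, $\cT(A)/A$ is non-decreasing.
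\end{prop}
\begin{proof}
We first study small discs. Take a point where $|\Rm|$ is maximal. The holomorphic sectional curvature at this point has mean zero and determines $\Rm$. So it takes a value $k_0\ge c\sup|\Rm|$. On the corresponding line in K\"ahler normal coordinates, the metric is $(1-\frac{k_0}2|z|^2+O(|z|^3))|dz|^2$. The small round discs in this line have $T=\frac A2+\frac{k_0}{16\pi}A^2+o(A^2)$. Hence
\begin{equation}\label{small1}
\liminf_{A\to0}\kappa(A)\ge c\sup|\Rm|.
\end{equation}
We also have
\begin{equation}\label{small2}
\limsup_{A\to0}\cT(A)/A\le\tfrac12.
\end{equation}
Indeed, take a disc of small area, and let $\ell(t)$ be the length of the image of $|z|=e^t$. If $\ell(t)^2\le4\pi A_t$, the monotonicity formula shows that the image of $|z|\le e^t$ has small diameter. It then lifts to a holomorphic chart in which the metric is almost Euclidean, where the isoperimetric inequality for holomorphic discs applies. So in all cases
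$$4\pi A_t\le(1+o(1))\,\ell(t)^2\le(1+o(1))\,2\pi\,\tfrac d{dt}A_t.$$
Integration in $t$ gives (\ref{small2}).

Now fix $A^+<a(X)$ and $k>\max(0,\kappa(A^+))$. For small $\eps>0$, the function
$$\Phi_0(A)=\big(\tfrac12+\eps\big)A+kA^2-\eps A^3$$
has positive derivative on $[0,A^+]$, and $\Phi_0(A^+)>\cT(A^+)$. Let $m$ be the supremum of $T(f)/\Phi_0(A(f))$ over the discs with $0<A(f)\le A^+$.

Suppose $m>1$. By (\ref{small2}) and the proof of Lemma \ref{existence}, $m$ is attained by a disc with $0<A<A^+$. This disc maximizes (\ref{functional}) for $\Phi=m\Phi_0$ and $\psi=\chi=0$, and it satisfies $T=\Phi(A)$. Proposition \ref{second}, with $e=0$, gives
$$0\le A^2\Phi''(A)-2A\Phi'(A)+2\Phi(A)=-2m\eps A^3,$$
a contradiction. So $\cT\le\Phi_0$ on $(0,A^+]$.

Letting $\eps\to0$ and then varying $k$, we get $\kappa(A)\le\max(0,\kappa(A^+))$ for all $A\le A^+$. Together with (\ref{small1}), this proves the proposition.
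\end{proof}

\section{Proof of Theorem \ref{universal}}\label{proofuniversal}
We may assume that $X$ is not flat, and rescale so that $\sup|\Rm|=1$. Write $v=v(r)$. We will use large constants $C_1,C_2,C_3,C_0$, depending only on $n$ and chosen in this order. The constants $C$ and $c$ do not depend on them. Set
$$R:=C_0v^{-140},\qquad L:=Cv^{-2}R^{39/40}\ge1,$$
where the constant in $L$ is that of Corollary \ref{displacement}.

Assume, for a contradiction, that $r\ge v^{-3}R$. Then $R<r^2\le a(X)$. For $C_0$ large we also have
\begin{equation}\label{scales}
C_1L\le c\,v^{1/4}r,\qquad v^{-3}L^2\le C\,C_0^{-1/20}R^2.
\end{equation}

\subsubsection*{Step 1: Choice of a range of areas}
Let $A^-$ maximize $(R-A)^4\cT(A)$ on $[R/2,R]$. Set
$$\tau:=1-A^-/R\in(0,\tfrac12],\qquad A^+:=A^-+\tfrac12\tau R,\qquad M:=\cT(A^-).$$
The choice of $A^-$ and Proposition \ref{growth} give
\begin{equation}\label{M}
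M\ge(2\tau)^{-4}\cT(R/2)\ge c\,\tau^{-4}R^2,\qquad\cT(A^+)\le16M.
\end{equation}
Define $k$ by $(A^+/A^-)^k=128$, so that $2\le k\le C/\tau$. Let
$$\Phi(A):=\frac M8\left(\frac A{A^-}+\Big(\frac A{A^-}\Big)^k\right).$$
Then $\Phi(A^-)=M/4$ and $\Phi(A^+)>16M$. On $(0,A^+]$ we have
\begin{equation}\label{Phi}
2\cT(A)+2A\Phi'(A)+A^2\Phi''(A)\le C\tau^{-2}M.
\end{equation}
Let $f_1$ maximize $T-\Phi(A)$ among the twistor discs of area at most $A^+$. The maximal value $m_1$ is at least $3M/4$. Set $x_0=f_1(0)$.

\subsubsection*{Step 2: Choice of the potentials}
Let $\chi_0$ be given by Lemma \ref{potentials}(i) at the scale $L$. Let $\psi_0$ be given by Lemma \ref{potentials}(ii) at the scale $C_1L$, which is allowed by (\ref{scales}). Choose $C_3\ge1$ such that $|\psi_0|\le C_3v^{-1}L^2$ and $|\nabla\psi_0|\le C_3v^{-1}L$. Set
$$\mu:=C_2\tau^{-2},\qquad\tilde\mu:=C_3v^{-1}\mu,\qquad\psi:=\mu\psi_0,\qquad\chi:=\tilde\mu\chi_0.$$
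Thus $-\tilde\mu L^2\le\psi\le0$ and $|\nabla\psi|\le\tilde\mu L$. By (\ref{scales}) and (\ref{M}),
\begin{equation}\label{smallness}
\tilde\mu L^2\le\tilde\mu^2L^2\le\mu^{-1}\tilde\mu^3L^2\le\eps M,\qquad\eps:=C\,C_2^2C_3^3C_0^{-1/20}.
\end{equation}
By the choice of $C_0$, the number $\eps$ is as small as we wish.

Let $f$ maximize the functional (\ref{functional}) for these $\Phi$, $\psi$ and $\chi$. We use the notation of Proposition \ref{second}.

\subsubsection*{Step 3: The boundary of $f$ lies in $B(x_0,C_1L)$}
Since $\chi_0(x_0)\le8nL^2$, we have
$$\cF(f)\ge\cF(f_1)\ge m_1-2\pi(1+8n)\tilde\mu L^2\ge M/2.$$
This has two consequences.

First, $T-\Phi(A)\le m_1$ and $\psi\le0$, so $\chi_0(f(0))\le(1+8n)L^2$. Lemma \ref{potentials}(i) then gives
\begin{equation}\label{errors}
d(x_0,f(0))\le CL,\qquad\|e\|^2\le C\tilde\mu^2L^2,\qquad\cH\chi\le C\tilde\mu\ \text{ at }f(0).
\end{equation}

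Second, $T-\Phi(A)\ge M/2$. This excludes $A=A^+$. It also implies $A\ge A^-/2$, because $\cT(A)/A$ is non-decreasing. So Proposition \ref{second} applies, and
$$\lambda A\ge M/16.$$

By (\ref{smallness}) and (\ref{errors}), we may assume $\|e\|^2\le\lambda A/100$. Then (\ref{eta}) gives $\frac34\lambda A\le\|\eta\|^2\le2\lambda A$ and $(\eta,\eta)_c\le\|e\|^2$. Hence
\begin{equation}\label{gain}
(\eta,\eta)_\partial\ge\frac{\lambda A}2\ge\frac M{32},\qquad
\|f_t\|\le\frac{\|\eta\|+\|e\|}\lambda\le\frac{2A}{\sqrt{\lambda A}}\le\frac{8R}{\sqrt M}\le C.
\end{equation}
So the loop $f(\partial\bD)$ has length at most $C$. By Corollary \ref{displacement}, it contains a point at distance at most $L$ from $f(0)$. It is therefore contained in $B(x_0,CL)$. We choose $C_1$ larger than this constant.

\subsubsection*{Step 4: Conclusion}
By Step 3, we have $\cH\psi\ge\mu$ along $f(\partial\bD)$. Insert (\ref{Phi}), (\ref{errors}) and (\ref{gain}) in (\ref{key}), and use (\ref{smallness}). We obtain
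$$\frac{\mu M}{32}\le C\tau^{-2}M+C\tilde\mu^3L^2\le\Big(\frac C{C_2}+C\eps\Big)\mu M.$$
This is false when $C_2$, and then $C_0$, are large enough.

We conclude that $r<v^{-3}R=C_0v^{-143}$. Undoing the normalization gives $r^2\sup|\Rm|\le C_0^2v^{-286}$. Since $v\le1$, the theorem follows.\qed

\begin{rmk}\label{exponent}
If $X$ is a manifold, the Gauss--Bonnet formula on a rational curve gives the reverse inequality $\sup|\Rm|\ge c/a(X)$. So the factor $r^{-2}$ cannot be improved. The Taub--NUT space has no rational curve, and for large $r$ its maximal curvature is comparable to $r^{-2}v(r)^{-2}$. This suggests that the best exponent in Theorem \ref{universal} is $2$. We have not proved this.
\end{rmk}

\section{Application to wall divisors}\label{walls}
From now on, the constants may depend on $\cM$ and $W_0$. Let $(X,\varphi)\in\cM$, and let $g$ be a Ricci-flat K\"ahler metric of volume one on $X$, with period $W$. Write $d=d(W)$ and $\delta=\delta(W)$. By the Fujiki relation, $q(\omega_\zeta)$ is a constant.

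\subsection{Volume of balls and area of curves}
\begin{lemma}\label{diameter}
We have $\diam(X,g)\le Ce^d$. Consequently, $v(1)\ge c\,e^{-4nd}$.
\end{lemma}
\begin{proof}
First consider two Ricci-flat metrics $g'$, $g''$ of volume one which are K\"ahler for the same complex structure. Let $t$ be the distance between their periods. They have the same volume form, and the Fujiki relation gives $\int\tr_{g'}g''=4n\cosh t$.

Let $x,y$ realize the diameter of $g''$, and let $\phi=d_{g''}(x,\cdot)$. Then $|d\phi|^2_{g'}\le\tr_{g'}g''$. By (H4), the variance of $\phi$ is at most $C(\diam g')^2\cosh t$. On the other hand, the $g''$-balls of radius $\frac14\diam g''$ around $x$ and $y$ have volume at least $4^{-4n}$. So this variance is at least $c(\diam g'')^2$. Thus
\begin{equation}\label{onestep}
\diam g''\le Ce^{t/2}\diam g'.
\end{equation}

Now take bases $(e_j)$ of $W_0$ and $(e'_j)$ of $W$ as in Section \ref{reminderwalls}. Let $W_j$ be spanned by the $e'_i$ with $i\le j$ and the $e_i$ with $i>j$. Then $W_3=W$ and $\dist(W_{j-1},W_j)=t_j$.

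Neither $W_0$ nor $W$ lies on a wall, and $\cW$ is countable. So we can move the $e_j$ slightly inside $W_0$, and the $e'_j$ inside $W$, so that none of them is orthogonal to a wall class. The spaces $W_j$ remain positive, and $\dist(W_{j-1},W_j)\le t_j+1$. Moreover $W_{j-1}\cap W_j$ contains a plane which is orthogonal to no wall class.

Given a metric with period $W_{j-1}$, choose the complex structure $I_\zeta$ whose period is this plane. By (W1), its K\"ahler cone is the whole positive cone. So it carries a Ricci-flat metric of volume one with period $W_j$. Starting from the reference metric, we reach in three steps a metric with period $W$. It is isometric to $g$ by (W2). Since $\sum t_j\le2d$, inequality (\ref{onestep}) gives the diameter bound. The bound on $v(1)$ follows from (H1).
\end{proof}

\begin{lemma}\label{area}
We have $a(X)\ge c\,\delta\,e^{-d}$.
\end{lemma}
\begin{proof}
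Consider a curve in $(X,I_\zeta)$, and let $\gamma$ be its class in the dual lattice of $\Lambda$. It is non-zero and of type $(1,1)$. So $\gamma_W$ is a positive multiple of $\omega_\zeta$, and the area of the curve is a constant multiple of $\|\gamma_W\|_W$.

We claim that $\|\gamma_W\|_W\ge\|\gamma_{W^\perp}\|_W\tanh\delta$. We may assume $\gamma_{W^\perp}\ne0$. Let $\alpha$ be the positive multiple of $\gamma_{W^\perp}$ with $q(\alpha)=-q(\omega_\zeta)$. For $0\le t<\delta$, the class $\cosh t\,\omega_\zeta+\sinh t\,\alpha$ and the holomorphic 2-form of $I_\zeta$ define a three-space at distance $t$ from $W$. This three-space lies on no wall. By (W1) all these classes are K\"ahler, so they are positive on the curve. This proves the claim.

Using (\ref{grass}), we conclude that
$$\|\gamma_W\|_W\ge c\,\delta\,\|\gamma\|_W\ge c\,\delta\,e^{-d}\|\gamma\|_{W_0}\ge c\,\delta\,e^{-d}.\qedhere$$
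\end{proof}

\subsection{Harmonic forms}
\begin{lemma}\label{forms}
Let $\alpha$ be a harmonic 2-form whose class is orthogonal to $W$, and let $\Theta=1+\sup|\Rm|$. Then
$$\sup|\alpha|\le C\,\Theta\,v(1)^{-1/2}\|\alpha\|_{L^2}.$$
\end{lemma}
\begin{proof}
The form $\alpha$ is of type $(1,1)$ for every $I_\zeta$. So the non-negative symmetric tensor $Q_{ij}=\alpha_{ik}\alpha_{jk}$ is invariant under $I$, $J$ and $K$. Since $\alpha$ is closed and coclosed, we have $\Div Q=\frac14d(\tr Q)$. With $H_t=H_t(x,\cdot)$, Lemma \ref{harnack} gives
$$\frac d{dt}\int(\tr Q)H_t=4\int\langle Q,\nabla^2H_t\rangle=\int\langle Q,\cH H_t\rangle\ge-\frac2t\int(\tr Q)H_t.$$
So $t^2P_t|\alpha|^2$ is non-decreasing in $t$. The Bochner formula gives $\Delta|\alpha|^2\ge-C\Theta|\alpha|^2$. Therefore, using (H2),
$$|\alpha|^2\le CP_{1/\Theta}|\alpha|^2\le C\Theta^2P_1|\alpha|^2\le C\Theta^2v(1)^{-1}\|\alpha\|_{L^2}^2.\qedhere$$
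\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{boundary}}
\begin{proof}[Proof of Theorem \ref{main}]
We start with the lower bound. Let $D\in\cW$, and let $t$ be the distance from $W$ to its wall. Choose $\zeta$ such that $D_W$ is a positive multiple of $\omega_\zeta$. Then $D$ is a wall divisor of $(X,I_\zeta)$.

Let $\alpha$ be the harmonic form whose class is the positive multiple of $D_{W^\perp}$ with $q(\alpha)=-q(\omega_\zeta)$. It is a primitive $(1,1)$-form. By the Hodge--Riemann and Fujiki relations, $\|\alpha\|_{L^2}$ depends only on $n$.

By (\ref{grass}), the class of $\omega_\zeta+(\tanh t)\,\alpha$ is orthogonal to $D$. By (W1), this form cannot be everywhere positive, so $t\sup|\alpha|\ge c$. Lemmas \ref{diameter} and \ref{forms} then give $t\,\Theta\ge c\,e^{-2nd}$. This holds for every wall, and $\Theta\ge1$. Hence $\delta\,\Theta\ge c\,e^{-2nd}$. In particular $\delta>0$.

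For the upper bound, apply Theorem \ref{universal} with $r^2=c\,\delta\,e^{-d}\le1$, as Lemma \ref{area} allows. By Lemma \ref{diameter}, $v(r)\ge v(1)\ge c\,e^{-4nd}$. We obtain $\sup|\Rm|\le C\delta^{-1}e^{(1200n+1)d}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{boundary}]
Here the constants also depend on $X$, $\omega$ and $\beta$. Let $P$ be the real plane defined by the holomorphic 2-form, and let $W^t$ be the period of $g_t$. By (W3) and (\ref{grass}), if the wall of $D$ passes within distance $1$ of $W$, then $\|D\|_W\le C$. In particular the walls are locally finite in $\Gr$. It suffices to treat small $t$.

(i) The volumes of the $g_t$ stay between two positive constants, and $W^t$ converges to $P\oplus\mathbb R\beta$. This limit lies on finitely many walls. By (W1) it lies on at least one, because $\beta$ is not K\"ahler. Each of these walls comes from a wall divisor $D$ of $X$ with $(D,\beta+t\omega)_q=t(D,\omega)_q\ne0$. So $\delta(W^t)$ is comparable to $t$, and Theorem \ref{main} applies.

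(ii) We may assume that $\beta$ is integral. Now $q(\beta+t\omega)$ is comparable to $t$. Hence $e^{d(W^t)}\le Ct^{-1/2}$ and $\|\beta\|_{W^t}\le C\sqrt t$.

Let $D$ be a wall class whose wall passes within distance $1$ of $W^t$. Then $|(D,\beta)_q|\le C\sqrt t$, so $(D,\beta)_q=0$. The plane $P$ is a maximal positive subspace of $\beta^\perp/\mathbb R\beta$. Both $q(D)$ and the projection $D_P$ are bounded. So the image of $D$ in this quotient belongs to a finite set independent of $t$.

Therefore either $q(D_P)\ge c$, or $D$ is a wall divisor of $X$. In the second case $|(D,\omega)_q|\ge c$, because $P\oplus\mathbb R\omega$ is at positive distance from the walls. In both cases $\|D_{W^t}\|_{W^t}\ge c\sqrt t$. Thus $\delta(W^t)\ge c\sqrt t$.

Finally, $g_t$ is obtained from a metric of volume one by multiplication by a factor comparable to $\sqrt t$. Theorem \ref{main} then gives $\sup|\Rm(g_t)|\le Ct^{-1-N/2}$.
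\end{proof}

\end{document}
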